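# SHARP SOBOLEV SMOOTHING FOR CURVATURE-DAMPED AVERAGES OVER ARBITRARY HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

*MSC classification: 42B20 (Primary), 42B10, 44A12 (Secondary)*

## Abstract

Sogge and Stein showed that a high power of the Gaussian curvature $\kappa$ restores the optimal Fourier decay of the surface measure $\sigma$ on any smooth hypersurface. We determine, up to the endpoint, the smoothing produced by every power of the curvature on every space $L^p$. No convexity or finite type condition is imposed. The result is the following.

*Let $d\ge2$ and $1<p<\infty$, and let $\alpha>0$ not be an even integer. Convolution with $|\kappa|^\alpha\psi\,d\sigma$, where $\psi$ is a test function on a smooth hypersurface of $\mathbf R^{d+1}$, maps $L^p$ into $L^p_s$ whenever*
$$s<\min\Big\{d\alpha,\ \frac{1+(d-1)\alpha}{2},\ 1+\alpha,\ \frac dp,\ \frac d{p'}\Big\}.$$
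*For every $s$ above this minimum, the statement fails on the graph of some polynomial.*

The proof rests on bounds for the Jacobian of the gradient of a phase near its critical set, which need not be isolated.

## 0. Introduction.

Let $S$ be a smooth hypersurface in $\mathbf R^{d+1}$, $d\ge 2$, with surface measure $\sigma$ and Gaussian curvature $\kappa$, and let $\psi\in C_c^\infty(S)$. If $\kappa$ does not vanish, the Fourier transform of $\psi\,d\sigma$ is $O(|\xi|^{-d/2})$. Convolution with this measure then gains $d/p_*$ derivatives in $L^p$, where $p_*=\max(p,p')$ (see [St], chapters VIII and IX).

When $\kappa$ vanishes, the gain depends on the singularities of $S$ in a complicated way. It is known only in special cases as soon as $d\geq3$ (see [ISS], [IT]). Sogge and Stein [SS] proposed to compensate for the degeneracy with a weight, that is, to consider
$$
\mu_\alpha=|\kappa|^\alpha\,\psi\,d\sigma,\qquad A_\alpha f=f*\mu_\alpha .\tag{0.1}
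$$
They proved that the power $2d$ restores the decay $|\xi|^{-d/2}$ on every $S$. This raises the problem of finding how much smoothing a given power of the curvature guarantees.

Most of the later work concerns Fourier decay on convex hypersurfaces of finite type. The power was lowered in that setting by Cowling and Mauceri [CM] and by Cowling, Disney, Mauceri and Müller [CDMM]. The latter authors also showed that the natural candidate $\alpha=1/2$ can fail when $d\ge5$. Lee and Oh [LO] proved that it suffices for convex analytic hypersurfaces of finite type when $d=2,3$, and up to a logarithm when $d=4$. Without convexity, $\alpha=1/2$ fails already for $d=2$ [CKZ], although Gressman [Gr] obtained positive results for a large class of phases in two variables. We know of no published sharp result, on $L^2$ or on $L^p$, for arbitrary hypersurfaces in arbitrary dimension.

To describe the answer, put
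$$
\beta(\alpha)=\min\Big\{d\alpha,\ \frac{1+(d-1)\alpha}2,\ 1+\alpha,\ \frac d2\Big\}\tag{0.2}
$$
if $\alpha>0$ is not an even integer, and $\beta(\alpha)=d/2$ if it is. We prove (Theorems 2.2 and 3.1) that the supremum of the $s$ for which $A_\alpha$ maps $L^p$ into $L^p_s$ on every smooth hypersurface is
$$
\min\{\beta(\alpha),\ d/p_*\}.\tag{0.3}
$$
We do not decide what happens when $s$ equals this number.

According to (0.3), the gain on $L^p$ is the same as on $L^2$ until it reaches the ceiling $d/p_*$. This does not follow from the case $p=2$ by analytic interpolation. For instance, when $p\ge d+1$, interpolation reaches the ceiling only for $\alpha\ge\max(2,d-2)/p$, whereas the true threshold is $\alpha=1/p$.

Section 1 contains the estimates for polynomial phases. Two of them carry the argument. Lemma 1.3 shows that the Jacobian of the gradient has very little mass near its own zeros. Lemma 1.4 bounds the square of an oscillatory integral by the measure of its near-critical set, on balls where the minors of the Hessian are almost constant. In section 2 we cut the measure into such balls and prove the upper bound. The examples are in section 3.

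Several ingredients are borrowed. Changing variables by the gradient to bound a near-critical set is a standard device, used for instance in [ABZ]. Passing from polynomials to smooth functions by Taylor approximation on small balls is done as in [LY]. Radial counterexamples go back to [CDMM] and [CKZ].

## 1. Polynomial phases with degenerate Hessian.

Let $B$ be the unit ball. We denote by $\mathcal P_m$ the set of real polynomials $\phi$ on $\mathbf R^d$, of degree at most $m$, such that $\|\phi''\|\le1$ on $2B$. All the derivatives of order at least two of such polynomials are uniformly bounded on $2B$. We write
$$H=H_\phi=\det\phi'',\qquad \Psi(x)=\phi(x)-z\cdot x\quad(z\in\mathbf R^d).$$

A *bump* on a ball $D$ of radius $\ell$ is a smooth function $b$ supported in $D$, with $|\partial^\gamma b|\le C_\gamma\ell^{-|\gamma|}$ for all $\gamma$. Implicit constants may depend on $d$, $m$, $\alpha$, the $C_\gamma$ and auxiliary exponents. They never depend on $\phi$, on $z$ or on a frequency.

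Let $b$ be a bump on a ball $D\subset2B$ with center $y$ and radius $\ell$. If $|\nabla\Psi(y)|\ge2\ell$, rescaling to the unit ball and integrating by parts gives, for every $N$,
$$
\Big|\int e^{i\tau\Psi}b\,dx\Big|\lesssim\ell^d\,\big(|\tau|\,\ell\,|\nabla\Psi(y)|\big)^{-N}.\tag{1.1}
$$

For a nonzero polynomial $P$, let $r_P(x)$ be the distance from $x$ to the zero set of $P$ in $\mathbf C^d$. The following facts are classical (compare [Hö2], Lemma 11.1.4).

**Lemma 1.1.** *Let $P\neq0$ have degree at most $M$, and let $\delta>0$. With $C=C(d,M)$:*

*(i) if $w\in\mathbf C^d$ and $|w|<r_P(x)$, then $|P(x+w)-P(x)|\le2^M|P(x)|\,|w|/r_P(x)$;*

*(ii) if $r_P(x)\le\delta$, there is $\gamma\ne0$ such that $\partial^\gamma P(x)\neq0$ and $|P(x)|\le(C\delta)^{|\gamma|}|\partial^\gamma P(x)|$;*

*(iii) the set $\{x\in2B:\ r_P(x)\le\delta\}$ has measure at most $C\delta$.*

**Proof.** For (i), factor $P$ on the complex line through $x$ and $x+w$. For (ii), expand $P$ about $x$ and evaluate it at a nearest zero.

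For (iii), take $\gamma$ as in (ii) and choose multi-indices $0=\gamma_0,\gamma_1,\dots,\gamma_k=\gamma$, each obtained from the preceding one by adding a unit vector. Let $l$ be the last index at which $(C\delta)^l|\partial^{\gamma_l}P(x)|$ is maximal. Then $l\ge1$, and $f=\partial^{\gamma_{l-1}}P$ satisfies
$$|f(x)|\le C\delta\,|\partial_if(x)|\neq0$$
for some $i$. On the line through $x$ parallel to the $i$-th axis, $\partial_if/f$ is the sum of $(x_i-\zeta)^{-1}$ over the complex roots $\zeta$ of $f$. Hence $x_i$ is within $MC\delta$ of one of these at most $M$ roots. There are boundedly many pairs $(f,i)$, and Fubini's theorem concludes the proof. $\diamondsuit$

**Lemma 1.2.** *Let $F_1,\dots,F_k$ be quotients of real polynomials of degree at most $M$. Let $E\subset2B$ be a Borel set on which the denominators do not vanish and $|F_j|\le\epsilon_j$ for all $j$. Then*
$$\int_E|dF_1\wedge\dots\wedge dF_k|\,dx\le C(d,M)\,\epsilon_1\cdots\epsilon_k .$$

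**Proof.** It is enough to integrate one $k\times k$ minor of the Jacobian matrix. Fix the $d-k$ variables which do not occur in it. By Bézout's theorem, the resulting map of $k$ variables takes each value at no more than $M^k$ points where this minor is nonzero. Apply the area formula, then integrate in the remaining variables. $\diamondsuit$

**Lemma 1.3.** *Let $\phi\in\mathcal P_m$, $H\not\equiv0$, and let $E_\epsilon=\{x\in2B:\ |\nabla\Psi(x)|\le\epsilon\}$. Then*
$$
\int_{E_\epsilon}|H|\lesssim\epsilon^d.\tag{1.2}
$$
*One has $|H|\lesssim r_H$ on $2B$. Moreover, for $0<\delta\le\epsilon$,*
$$
\int_{E_\epsilon\cap\{r_H\le\delta\}}|H|\lesssim\delta^2\epsilon^{d-2}.\tag{1.3}
$$

**Proof.** For $I\subset\{1,\dots,d\}$ put $\omega_I=\bigwedge_{i\in I}d(\partial_i\Psi)$, with $\omega_\emptyset=1$. Each factor is a row of $\phi''$ and has norm at most $1$. Lemma 1.2 gives
$$\int_{E_\epsilon}|\omega_I|\lesssim\epsilon^{|I|},$$
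which contains (1.2). The bound $|H|\lesssim r_H$ follows from Lemma 1.1(ii), since $H$ and its derivatives are bounded.

In (1.3) we may assume $\delta\le1$. If we differentiate a determinant $k$ times, at least $d-k$ of its rows remain untouched in each term. Therefore, for $|\gamma|=k$,
$$
|\partial^\gamma H|\lesssim\sum_{|I|=\max(d-k,0)}|\omega_I|.\tag{1.4}
$$

Put $\delta_1=C\delta$, with $C$ as in Lemma 1.1(ii). Consider first the part of $E_\epsilon$ where $|H|\le2\delta_1^{k}|\partial^\gamma H|$ for some $\gamma$ with $k=|\gamma|\ge2$. By (1.4), the integral of $|H|$ over this part is bounded by a finite sum of terms $C\delta^k\epsilon^{\max(d-k,0)}$. Each of them is $O(\delta^2\epsilon^{d-2})$, because $\delta\le\min(\epsilon,1)$.

By Lemma 1.1(ii), it remains to consider, for each $j$, the set $E\subset E_\epsilon$ on which
$$2\delta_1^2\,|\partial_j^2H|<|H|\le\delta_1|\partial_jH|.$$
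On $E$ we have $|H\,\partial_j^2H|\le\frac12(\partial_jH)^2$. The rational function $F=H/\partial_jH$ thus satisfies
$$|F|\le\delta_1,\qquad\partial_jF\ge1/2\qquad\text{on }E.$$

Let $\nu=dF/|dF|$, and write $d(\partial_i\Psi)=c_i\nu+\eta_i$ with $\eta_i$ orthogonal to $\nu$. Then $|c_i|\le1$, $|\eta_i|\le1$, and $|\bigwedge_{i\in J}\eta_i|=|\nu\wedge\omega_J|$ for every $J$. Expanding $\omega_I$ for $|I|=d-1$, we obtain on $E$
$$|\omega_I|\lesssim\sum_{|J|=d-2}|\nu\wedge\omega_J|\le2\sum_{|J|=d-2}|dF\wedge\omega_J|.$$
By (1.4) and Lemma 1.2,
$$\int_E|H|\le\delta_1\int_E|\partial_jH|\lesssim\delta\sum_{|J|=d-2}\int_E|dF\wedge\omega_J|\lesssim\delta\cdot\delta\,\epsilon^{d-2}.\qquad\diamondsuit$$

We now come to the oscillatory estimate. Let $\Theta$ be a smooth real function on a ball of $\mathbf R^n$, and let $K\ge1$. We call $\Theta$ *$K$-steady* if there are positive numbers $\Lambda_1,\dots,\Lambda_n$ such that the following holds on the ball, for $1\le k\le n$ and $\Pi_k=\Lambda_1\cdots\Lambda_k$:

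- every $k\times k$ minor $\Delta$ of $\Theta''$ satisfies $|\Delta|\le K\Pi_k$, and $|\partial^\gamma\Delta|\le C_\gamma\Pi_k$ for all $\gamma$;
- the leading principal $k\times k$ minor satisfies $|\Delta|\ge\Pi_k/K$.

No relation between the sizes of the $\Lambda_k$ is assumed.

**Lemma 1.4.** *There is $A=A(n,K)\ge3$ with the following property. If $\Theta$ is $K$-steady on $AB\subset\mathbf R^n$ and $b$ is a bump on $B$, then for all $L\ge1$ and all $N$,*
$$
\Big|\int e^{i\Theta}b\,dy\Big|^2\lesssim\big|\{y\in AB:\ |\nabla\Theta(y)|\le L\}\big|+L^{-N}.\tag{1.5}
$$
*The implicit constant depends only on $n$, $K$, $N$ and the constants $C_\gamma$.*

**Proof.** We argue by induction on $n$. For $n=0$ the statement is trivial, with the convention that $\mathbf R^0$ has measure $1$. We may assume that $L$ is large. Put
$$A'=A(n-1,K^2),\qquad R=K\big(1+nK(A'+1)\big),\qquad A=A'+R+3 .$$
All the derivatives of $\Theta$ of order at least two are $O(\Lambda_1)$.

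Suppose first that $\Lambda_1\le L^{1/2}$. If $|\nabla\Theta(0)|\le L/2$, then $|\nabla\Theta|\le L$ on $B$, and (1.5) is clear. Otherwise, integration by parts shows that the integral is $O(L^{-N})$.

Suppose now that $\Lambda_1>L^{1/2}$, and write $y=(y_1,y')$ and $h=\Theta/\Lambda_1$. The derivatives of $h$ of order at least two are bounded, with $|h_{11}|\ge1/K$ and $|h_{1j}|\le K$. If $|h_1|\ge1$ throughout $B$, integration by parts in $y_1$ gives the bound $O(\Lambda_1^{-2N})$, which suffices.

Otherwise there is $y^0\in B$ with $|h_1(y^0)|<1$. For $|y'|<A'$ we then have $|h_1(y_1^0,y')|\le R/K$. Consequently $h_1(\cdot,y')$ has a unique zero $g(y')$, with $|g(y')|\le R+1$. By implicit differentiation, all the derivatives of $g$ are bounded. Put
$$\widetilde\Theta(y')=\Theta(g(y'),y').$$

By Taylor's formula, $h(y)-h(g(y'),y')=\pm u^2$. Here $y_1\mapsto u$ is a change of variable which, together with its inverse, has bounded derivatives in all variables. It follows that
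$$
\int e^{i\Theta}b\,dy_1=\Lambda_1^{-1/2}e^{i\widetilde\Theta(y')}\,\widetilde b(y'),\qquad
\widetilde b(y')=\Lambda_1^{1/2}\int e^{\pm i\Lambda_1u^2}c(u,y')\,du ,
$$
where $c$ has bounded support and bounded derivatives. The Fourier transform of $\Lambda_1^{1/2}e^{\pm i\Lambda_1u^2}$ has constant modulus, independent of $\Lambda_1$. Applying Parseval's formula to each $y'$-derivative, we see that $\widetilde b$ is a bump on the unit ball of $\mathbf R^{n-1}$.

The Hessian of $\widetilde\Theta$ is the Schur complement of $\Theta_{11}$ in $\Theta''$. Its minor with rows $I$ and columns $J$ is therefore the minor of $\Theta''$ with rows $\{1\}\cup I$ and columns $\{1\}\cup J$, divided by $\Theta_{11}$ and evaluated at $(g(y'),y')$. Hence $\widetilde\Theta$ is $K^2$-steady on the ball of radius $A'$, with the numbers $\Lambda_2,\dots,\Lambda_n$. The induction hypothesis gives
$$
\Big|\int e^{i\Theta}b\,dy\Big|^2\lesssim\Lambda_1^{-1}\big|\{|y'|<A':\ |\nabla\widetilde\Theta(y')|\le L/2\}\big|+L^{-N}.
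$$

Finally, $\nabla\Theta(g(y'),y')=(0,\nabla\widetilde\Theta(y'))$. So if $y'$ belongs to the last set and $|y_1-g(y')|\le(nK\Lambda_1)^{-1}$, then $y\in AB$ and $|\nabla\Theta(y)|\le L$. Fubini's theorem gives (1.5). $\diamondsuit$

## 2. Decomposition of the measure and Sobolev estimates.

For $\phi\in\mathcal P_m$, $t\ge2$ and $u\in L^1(B)$, define
$$
S_t(u)=\sup_{z\in\mathbf R^d,\ |\tau|\ge t}\Big|\int e^{i\tau(\phi(x)-z\cdot x)}u(x)\,dx\Big|\le\|u\|_1 .
$$
For $0<\theta\le1$, put $s_\theta=\min\{\beta(\alpha),\ d\theta/2\}$. The next statement splits the damped density into pieces for which mass and oscillation can be traded against each other.

**Proposition 2.1.** *Let $\phi\in\mathcal P_m$, let $a$ be a bump on $B$, and let $t\ge2$. Then $|H|^\alpha a$ is a sum of $O(\log^2t)$ functions $u$, each satisfying $|u|\le|H|^\alpha|a|$ and, for every $\varepsilon>0$,*
$$
\|u\|_1^{1-\theta}\,S_t(u)^\theta\lesssim t^{-s_\theta+\varepsilon}.\tag{2.1}
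$$

**Proof.** We may assume $H\not\equiv0$. We write $X\lessapprox Y$ when $X\lesssim t^\varepsilon Y$ for every $\varepsilon>0$. Throughout, $L=t^\eta$ with $\eta>0$ arbitrarily small, so that terms $O(L^{-N})$ are smaller than any prescribed power of $1/t$.

If $\alpha$ is an even integer, we take the single function $u=H^\alpha a$. Split $a$ into bumps on boundedly overlapping balls $D$ of radius $t^{-1/2}$. On each $D$ the polynomial $H^\alpha$ has the derivative bounds of a bump, multiplied by $\sup_D|H|^\alpha$. Moreover,
$$|D|\sup_D|H|^\alpha\le|D|\sup_D|H|\lesssim\int_D|H| .$$
By (1.1), only the balls on which $|\nabla\Psi|\lesssim Lt^{-1/2}$ contribute. Then (1.2) gives $S_t(u)\lessapprox t^{-d/2}$, which proves (2.1). From now on, $\beta(\alpha)$ is given by (0.2).

*The decomposition.* Let $r_*$ be the minimum of $r_\Delta$ over all the minors $\Delta\not\equiv0$ of $\phi''$, of all orders. In particular $r_*\le r_H$. The function
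$$
\rho=\max\big\{\min(r_*,1),\ \min(r_H,t^{-1/2}),\ t^{-1}\big\}
$$
is $1$-Lipschitz and takes its values in $[t^{-1},1]$. Let $A=A(d,2)$ be given by Lemma 1.4, and let $c=c(d,m)>0$ be small.

The Whitney construction ([Hö1], section 1.4) provides points $x_j\in\overline B$ and balls $B_j$ with centers $x_j$ and radii $\ell_j=c\rho(x_j)$. It also provides bumps $\chi_j\ge0$ on $B_j$ whose sum is $1$ on $B$. The concentric balls $AB_j$ lie in $2B$ and have bounded overlap. We distinguish three types of indices:

- type 0: $r_H(x_j)\le t^{-1}$, so that $\rho(x_j)=t^{-1}$;
- type I: $t^{-1}<r_H(x_j)<t^{-1/2}$, so that $\rho(x_j)=r_H(x_j)$;
- type II: $r_H(x_j)\ge t^{-1/2}$, so that $\rho(x_j)=\max\{\min(r_*(x_j),1),\,t^{-1/2}\}$.

For types I and II we have $\rho(x_j)\le r_H(x_j)$. By Lemma 1.1(i), $H/H(x_j)$ is then close to $1$ on the complex ball with center $x_j$ and radius $(A+1)\ell_j$.

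The balls of type 0 lie in $\{r_H\le2/t\}$. By Lemmas 1.1(iii) and 1.3, they carry a mass $O(t^{-1-\alpha})$. The remaining balls with $|H(x_j)|<t^{-d/\alpha}$ carry a mass $O(t^{-d})$. Together they give one function $u$ which satisfies (2.1).

We sort the other indices according to their type and to the dyadic numbers $\lambda,\delta\le1$ such that
$$\lambda\le|H(x_j)|<2\lambda,\qquad\delta\le\rho(x_j)<2\delta .$$
There are $O(\log^2t)$ classes. Fix one of them; from now on $j$ runs over this class. The corresponding function is
$$u=\lambda^\alpha\sum_jb_j,\qquad b_j=\lambda^{-\alpha}|H|^\alpha a\chi_j ,$$
and $b_j$ is a bump on $B_j$.

On $U=\bigcup_jAB_j$ we have $|H|\approx\lambda$. If $\delta<1$, we also have $r_*\le3\delta$ on $U$. Lemma 1.1(iii) therefore gives $|U|\lesssim\delta$, and the class has $O(\delta^{1-d})$ elements. Put
$$T=\sup_{z,\ |\tau|\ge t}\ \sum_j\Big|\int e^{i\tau\Psi}b_j\,dx\Big| .$$
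Then $T\lesssim\delta$, and
$$
\|u\|_1^{1-\theta}S_t(u)^\theta\lesssim Q:=\lambda^\alpha\,\delta^{1-\theta}\,T^\theta.\tag{2.2}
$$

Let $\delta_0=\min(\delta,t^{-1/2})$ and $\epsilon=4L/(t\delta_0)$, so that $\epsilon\ge4\delta_0$. Split each $b_j$ into bumps on boundedly overlapping balls contained in $3B_j$, with radii comparable to $\delta_0$ and at most $\delta_0$. By (1.1), those on which $|\nabla\Psi|$ exceeds $\epsilon$ somewhere contribute $O(L^{-N})$ in all. Hence
$$
T\lesssim\lambda^{-1}\sup_z\int_{U\cap\{|\nabla\Psi|\le\epsilon\}}|H|\;+\;L^{-N}.\tag{2.3}
$$

*Classes of type I.* Here $t^{-1}\lesssim\delta\le t^{-1/2}$ and $r_H\le3\delta$ on $U$. Lemma 1.3 and (2.3) give
$$\lambda\lesssim\delta,\qquad T\lessapprox\lambda^{-1}\delta^2(t\delta)^{2-d}.$$
Let $\theta_0=\min(\alpha,\theta)$. In (2.2), use this bound for the factor $T^{\theta_0}$, and the bound $T\lesssim\delta$ for the factor $T^{\theta-\theta_0}$. We get
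$$
Q\lessapprox\lambda^{\alpha-\theta_0}\,\delta^{1+\theta_0}(t\delta)^{(2-d)\theta_0}\lesssim\delta^{1+\alpha}(t\delta)^{(2-d)\theta_0}.
$$
The last expression is a power of $\delta$, so it suffices to examine the ends of the range.

At $\delta=t^{-1}$ it equals $t^{-1-\alpha}$. At $\delta=t^{-1/2}$ it equals $t^{-(1+\alpha+(d-2)\theta_0)/2}$. If $\theta_0=\alpha$, this is $t^{-(1+(d-1)\alpha)/2}$. If $\theta_0=\theta$, it is at most $t^{-d\theta/2}$, because then $1+\alpha\ge2\theta$. Thus (2.1) holds.

*Classes of type II.* Here $t^{-1/2}\lesssim\delta\le1$. We claim that
$$
T\lessapprox\min\big\{\delta,\ \ (t^d\lambda\,\delta^{d-1})^{-1/2},\ \ t^{-d/2}\lambda^{-1}\big\}.\tag{2.4}
$$
The first bound is already known, and the third follows from (2.3) and (1.2). When $\delta\le t^{-1/2}$, the second is comparable to the geometric mean of the other two.

Assume then that $\delta>t^{-1/2}$, so that $\rho(x_j)\le r_*(x_j)$. Choose an orthogonal matrix $O$ which diagonalizes $\phi''(x_j)$, with the eigenvalues in order of decreasing modulus. Set
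$$\Theta(y)=\tau\Psi(x_j+\ell_jOy).$$
Let $\Lambda_1\ge\dots\ge\Lambda_d>0$ be the moduli of the eigenvalues of $\Theta''(0)$.

If $c$ is small enough, Lemma 1.1(i) shows that every minor of $\phi''$ varies by at most $2^{-d-1}$ times its modulus at $x_j$, on the complex ball of radius $(A+1)\ell_j$. The Hilbert–Schmidt norm of the matrix of $k\times k$ minors is invariant under $O$. For $\Theta''(0)$, this norm is at most $2^d\Pi_k$. Hence every $k\times k$ minor of $\Theta''(y)$ differs from its value at $0$ by at most $\Pi_k/2$, for complex $y$ with $|y|\le A+1$. Together with Cauchy's estimates, this shows that $\Theta$ is $2$-steady on $AB$.

Lemma 1.4 now gives, in the original variables,
$$
\Big|\int e^{i\tau\Psi}b_j\,dx\Big|^2\lesssim\delta^d\,\Big|AB_j\cap\Big\{|\nabla\Psi|\le\frac{L}{ct\delta}\Big\}\Big|+L^{-N}.
$$
We sum over $j$, using the bounded overlap, the relation $|H|\approx\lambda$ on $U$, and (1.2):
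$$
\sum_j\Big|\int e^{i\tau\Psi}b_j\,dx\Big|^2\lessapprox\delta^d\,\lambda^{-1}(t\delta)^{-d}=(t^d\lambda)^{-1}.
$$
There are $O(\delta^{1-d})$ terms, so the Cauchy–Schwarz inequality yields the second bound in (2.4).

It remains to insert (2.4) in (2.2). Up to constants, we may take $t^{-1/2}\le\delta\le1$. Put
$$\lambda_1=\delta^{d-1},\qquad\lambda_2=t^{-d}\delta^{-d-1},$$
so that $\lambda_2\le\lambda_1\le1$. We use the first, second and third bounds of (2.4) on the intervals $(0,\lambda_2]$, $[\lambda_2,\lambda_1]$ and $[\lambda_1,1]$ respectively. They agree at the junctions.

The resulting majorant of $Q$ is a power of $\lambda$ on each interval, and it increases on the first one. Its maximum is therefore attained at $\lambda_2$, $\lambda_1$ or $1$. Each of these three values is a power of $\delta$, so only $\delta=1$ and $\delta=t^{-1/2}$ need be considered. This leaves the following cases.

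| $\delta$ | $\lambda$ | majorant of $Q$ |
|---|---|---|
| any | $1$ | at most $t^{-d\theta/2}$ |
| $1$ | $\lambda_2=t^{-d}$ | $t^{-d\alpha}$ |
| $t^{-1/2}$ | $\lambda_1=\lambda_2=t^{-(d-1)/2}$ | $t^{-(1+(d-1)\alpha)/2}$ |

All three are at most $t^{-s_\theta}$. This completes the proof. $\diamondsuit$

**Theorem 2.2.** *Let $S$ be a smooth hypersurface in $\mathbf R^{d+1}$, $d\ge2$, let $\psi\in C_c^\infty(S)$, and let $\alpha>0$ and $1<p<\infty$. Then $A_\alpha$ is bounded from $L^p$ to $L^p_s$ for every $s<\min\{\beta(\alpha),\,d/p_*\}$.*

**Proof.** Put $\theta=2/p_*$, so that the minimum in the statement is $s_\theta$. By a partition of unity, we may assume that $\psi$ is supported in a small neighborhood of a point of $S$. Choose a basis $v_1,\dots,v_{d+1}$ of vectors transverse to $S$ at this point. Every frequency $\xi$ satisfies $|\xi\cdot v_i|\gtrsim|\xi|$ for some $i$.

We split the frequencies into dyadic shells, and then into finitely many cones. On each cone we use linear coordinates whose last axis is the corresponding $v_i$. In these coordinates $S$ is the graph of a smooth function $\phi$. The measure $\mu_\alpha$ becomes $|H_\phi|^\alpha a\,dx$ with $a\in C_c^\infty$, since $\kappa$ is the product of $H_\phi$ and a smooth nonvanishing function.

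It is thus enough to prove that, for large $t$ and every $\varepsilon>0$,
$$
\|f*\mu_\alpha*\Phi_t\|_p\lesssim t^{-s_\theta+\varepsilon}\|f\|_p ,\tag{2.5}
$$
where $\|\Phi_t\|_1\lesssim1$ and $\widehat\Phi_t$ is supported in $\{t\le|\xi_{d+1}|\le|\xi|\le Ct\}$. The constants may now depend on $S$ and $\psi$. By the Riesz–Thorin theorem, every finite measure $\nu$ satisfies
$$
\|f*\nu*\Phi_t\|_p\lesssim\|\nu\|^{1-\theta}\Big(\sup_{\operatorname{supp}\widehat\Phi_t}|\widehat\nu|\Big)^{\theta}\|f\|_p .\tag{2.6}
$$

Let $r=t^{-\eta}$, with $\eta>0$ small. Write $a$ as a sum of $O(r^{-d})$ bumps $a_k$ on balls of radius $r$, with centers $y_k$. Fix $M_0\ge1$ such that $\|\phi''\|\le M_0/2$ near the support of $a$, and put
$$\phi_k(y)=M_0^{-1}r^{-2}\phi(y_k+ry),\qquad\widetilde a_k(y)=a_k(y_k+ry).$$
The Taylor polynomial $P_k$ of degree $m$ of $\phi_k$ at $0$ satisfies $\|\phi_k-P_k\|_{C^2(2B)}\lesssim r^{m-1}$. In particular $P_k\in\mathcal P_m$ when $t$ is large. We fix $m$, depending on $\eta$, so large that on $B$
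$$
t\,|\phi_k-P_k|+\big|\,|H_{\phi_k}|^\alpha-|H_{P_k}|^\alpha\big|\lesssim t^{-d}.\tag{2.7}
$$

Apply Proposition 2.1 to $P_k$ and $\widetilde a_k$, with the parameter $t'=tr^2$. Return to the variable $x$, and lift the resulting functions $u$ to the graph of $\phi$. By (2.7), the part of $\mu_\alpha$ corresponding to $a_k$ is the sum of a measure of mass $O(r^dt^{-d})$ and of $O(\log^2t)$ measures $\nu$ with
$$
\|\nu\|\lesssim r^d\|u\|_1,\qquad\sup_{\operatorname{supp}\widehat\Phi_t}|\widehat\nu|\lesssim r^d\big(S_{t'}(u)+t^{-d}\|u\|_1\big).
$$
Here $S_{t'}$ is taken with the phase $P_k$.

We use (2.6) and (2.1), and sum over $k$. Since $\|u\|_1\lesssim1$, the operator norm in (2.5) is at most a constant times
$$\big((tr^2)^{-s_\theta+\eta}+t^{-d\theta}\big)\log^2t .$$
As $s_\theta\le d\theta/2$ and $\eta$ is arbitrary, (2.5) follows. $\diamondsuit$

**Remark 2.1.** The three lines of the table already display the obstructions: a nondegenerate piece, an almost flat piece, and a thin shell around a curved set of critical points. The remaining exponent $1+\alpha$ comes from the balls of types 0 and I. It reflects the lack of smoothness of $|H|^\alpha$, which is why it disappears when $\alpha$ is an even integer.

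## 3. Optimality and the critical order of damping.

We shall use Erdélyi's formula ([Er], sections 2.8 and 2.9). If $b\in C_c^\infty([0,\infty))$, $q>0$ and $k\ge1$ is an integer, then as $t\to+\infty$
$$
\int_0^\infty e^{\pm itv^k}v^{q-1}b(v)\,dv=\frac1k\,\Gamma\Big(\frac qk\Big)e^{\pm i\pi q/2k}\,b(0)\,t^{-q/k}+o(t^{-q/k}).\tag{3.1}
$$

**Theorem 3.1.** *Let $d\ge2$, $\alpha>0$, $1<p<\infty$ and $s>\min\{\beta(\alpha),\,d/p_*\}$. There are a polynomial graph $S$ and a function $\psi\in C_c^\infty(S)$ such that $A_\alpha$ does not map $L^p$ boundedly into $L^p_s$.*

**Proof.** Suppose first that $s>d/p_*$. By duality we may assume $p\le2$. Take a paraboloid and a nonzero $\psi\ge0$. Let $\Phi$ be a nonzero radial Schwartz function whose Fourier transform is nonnegative and supported in an annulus. Its integral over any hyperplane through $0$ is positive.

Put $f_t=t^{d+1}\Phi(t\,\cdot)$, so that $\|f_t\|_p\approx t^{(d+1)/p'}$. For large $t$, we have $|A_\alpha f_t|\gtrsim t$ within a distance $c/t$ of a fixed open piece of $S$. Since $A_\alpha f_t$ has its frequencies in $\{|\xi|\approx t\}$,
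$$\|A_\alpha f_t\|_{L^p_s}\gtrsim t^s\|A_\alpha f_t\|_p\gtrsim t^{s+1/p'}.$$
Boundedness would force $s\le d/p'$, a contradiction.

In the remaining case, $\alpha$ is not an even integer and $s$ exceeds one of the first three numbers in (0.2). Fourier multipliers of $L^p$ are bounded functions. It therefore suffices to find $S$ and $\psi$ for which $t^s\,\widehat{\mu_\alpha}(0,-t)$ is unbounded.

Let $S$ be the graph of $\phi(x)=g(|x|^2)$. With $w=|x|^2$,
$$H=(2g'(w))^{d-1}\big(2g'(w)+4wg''(w)\big).$$
Given a test function $\chi$, we can choose $\psi$ so that $\mu_\alpha=|H|^\alpha\chi(|x|^2)\,dx$. Then
$$
\widehat{\mu_\alpha}(0,-t)=c_d\int_0^\infty e^{itg(w)}\,|H|^\alpha\,w^{d/2-1}\chi(w)\,dw .
$$

(a) Take $g=w^k$ and $\chi(0)=1$. Then $H$ is a positive multiple of $w^{(k-1)d}$. By (3.1), the exact order of decay is
$$\frac{d/2+(k-1)d\alpha}{k},$$
which tends to $d\alpha$ as $k\to\infty$.

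(b) Take $g=(w-1)^2$, with $\chi$ supported near $1$ and $\chi(1)=1$. Then $H=(4(w-1))^{d-1}(12w-4)$. The two sides of $w=1$ give the same leading term in (3.1). The exact order of decay is $(1+(d-1)\alpha)/2$.

(c) Take $g=w-\frac14(w-1)^2$, with the same $\chi$. Then $H=3(3-w)^{d-1}(1-w)$ and $g'(1)=1$. In the variable $v=g(w)-g(1)$, the integral becomes a unimodular factor times
$$
\int_{\mathbf R}e^{itv}|v|^\alpha b(v)\,dv=-2\,\Gamma(1+\alpha)\sin\Big(\frac{\pi\alpha}2\Big)\,b(0)\,t^{-1-\alpha}+o(t^{-1-\alpha}),
$$
with $b(0)\ne0$. The leading coefficient is nonzero because $\alpha$ is not an even integer.

One of these three families has an order of decay smaller than $s$. $\diamondsuit$

For $p=2$, the Sobolev estimate is equivalent to Fourier decay. Solving the inequality $\beta(\alpha)\ge d/p_*$ for $\alpha$ gives the second part of the next statement.

**Corollary 3.2.** *(i) On every smooth hypersurface,*
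$$|\widehat{\mu_\alpha}(\xi)|\le C_\varepsilon(1+|\xi|)^{-\beta(\alpha)+\varepsilon}\qquad\text{for all }\varepsilon>0,$$
*and $\beta(\alpha)$ cannot be replaced by a larger number.*

*(ii) Suppose that $\alpha$ is not an even integer. Then $A_\alpha$ maps $L^p$ into $L^p_s$ for all $s<d/p_*$, on every smooth hypersurface, if and only if*
$$
\alpha\ \ge\ \max\Big\{\frac1{p_*},\ \frac{2d-p_*}{(d-1)\,p_*},\ \frac d{p_*}-1\Big\}.
$$

**Remark 3.1.** The threshold in (ii) equals $1/p_*$ as soon as $p_*\ge d+1$. At $p=2$ it equals $\max(1,d/2-1)$. Up to an arbitrarily small loss in the rate of decay, this is the number which replaces the exponent $2d$ of [SS].
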